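\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{fac}[theo]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ev}{ev}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Ab}{\mathbf{A}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\calK}{\mathscr{K}}
\newcommand{\calL}{\mathscr{L}}
\newcommand{\calO}{\mathscr{O}}
\newcommand{\calS}{\mathscr{S}}
\newcommand{\calT}{\mathscr{T}}
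\newcommand{\calV}{\mathscr{V}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakq}{\mathfrak{q}}

\title[Simply connected varieties violating the Hasse principle]
{In certain complete families\\ of simply connected varieties,\\
most locally soluble members\\ violate the Hasse principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Hasse principle, transcendental Brauer class, geometric sieve,
moduli scheme}
\subjclass[2020]{Primary 14G12; Secondary 11G35, 14F22, 14J10}

\begin{document}

\begin{abstract}
In each dimension $n \geq 2$, we construct complete families of simply
connected varieties of geometric Picard rank one over $\bbQ$ in which the
proportion of counterexamples to the Hasse principle, among the everywhere
locally soluble members, is arbitrarily close to one. Over an arbitrary number
field, we obtain a positive proportion of counterexamples, and hence Zariski
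density in a component of the moduli scheme. The results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

A smooth, projective, geometrically integral variety $X$ over a number field
$K$ is called \emph{locally soluble} if it has a point over every completion
of~$K$. It \emph{violates the Hasse principle} if it is locally soluble and
$X(K) = \emptyset$.

For varieties of general type, this is expected to be the normal behaviour.
B.~Poonen and J.\,F.~Voloch \cite{PV} conjecture that almost all hypersurfaces
of degree $d > n+2$ in $\Pb^{n+1}_\bbQ$ have no rational point, and they prove
that a positive proportion are locally soluble. For curves, there are
unconditional results. M.~Bhargava \cite{Bh1} showed that the proportion of the
hyperelliptic curves of genus $g$ that have a rational point tends to zero as
$g \to \infty$. Positive proportions of counterexamples to the Hasse principle
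are known for hyperelliptic curves of each genus \cite{BGW} and for plane
cubics~\cite{Bh2}.

These proofs use descent along \'etale coverings, which is not available for a
simply connected variety. If, in addition, the geometric Picard rank is one,
then there is no algebraic Brauer-Manin obstruction either. Transcendental
Brauer classes can still obstruct the Hasse principle. The first such
obstruction is due to D.~Harari \cite{Ha}, and B.~Hassett and
A.~V\'arilly-Alvarado \cite{HV} found one on a $K3$ surface of Picard rank one.
But in families, obstructions tend to be rare, because the primes of bad
reduction usually destroy them, cf.~\cite{Br}. To our knowledge, it has been
open whether a positive proportion of the members can violate the Hasse
principle in a family of simply connected varieties of Picard rank one that is
\emph{complete}, i.e.\ that contains all small deformations of its general
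member. Completeness excludes the device of taking subvarieties of one fixed
variety without rational points and ignoring their other deformations.

We answer this question affirmatively in every dimension $n \geq 2$. Moreover,
we obtain an analogue of Bhargava's theorem: the proportion tends to one along
a sequence of such families.
\smallskip

The families are explicit. Throughout the paper, we fix integers
\[
n \geq 2, \qquad s \geq n+11 \ \text{ with } \ 8 \mid s, \qquad k \geq 3,
\]
and put
\[
m := 3s-9, \qquad r := m-n, \qquad d := 6k.
\]
In particular, $s \geq 16$. Let $E$ be the orthogonal sum of $s/8$ copies of
the lattice $E_8$, with bilinear form $(\cdot,\cdot)$ and quadratic form
$e(x) := \frac12 (x,x)$. Fix a basis of $E$. Let $Z \subset \Ab^{3s}_\bbZ$ be
the scheme of the triples $(v_1,v_2,v_3)$ of vectors in $E$ such that
\begin{equation}
\label{eq_Z}
e(v_1) = e(v_2) = (v_1,v_3) = (v_2,v_3) = (v_1,v_2) + 4e(v_3) = 0,
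\end{equation}
and let $Z^\circ \subset Z$ be the open subscheme where the three vectors are
linearly independent. With a triple, we associate
\[
M := v_1v_2 - v_3^2 \in \Sym^2 E
\qquad \text{and} \qquad
P := v_1 \wedge v_2 \wedge v_3 \in \Lambda^3 E.
\]
Give the coordinates of $M$ weight two and those of $P$ weight three, and write
$\Pb$ for the resulting weighted projective space over $\bbZ$. Let
$W \subset \Pb$ be the closure of the image of $Z^\circ$. Its relative
dimension is~$m$.

Let $T \cong \Ab^D_\bbZ$ be the space of all $r$-tuples $F = (F_1,\ldots,F_r)$
of forms of weight $d$ in the coordinates of $M$ and $P$. We study the schemes
\[
X_F \subset W \colon \qquad F_1 = \cdots = F_r = 0.
\]
For a number field $K$, we order $T(\calO_K)$ by the naive height, the maximum
of the Archimedean absolute values of the coefficients. All densities refer to
this ordering.

\begin{theo}
\label{theo1}
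There is a dense open subset $U \subset T_\bbQ$ such that the following hold.
\begin{itemize}
\item[a)] For $F \in U$, the variety $X_F$ is smooth, projective, of dimension
$n$, and geometrically simply connected. Its canonical sheaf is ample. For all
$F \in T(\bbZ)$ outside a set of density zero, one has
$\Pic(X_{F,\overline\bbQ}) \cong \bbZ$.
\item[b)] Suppose that $n \geq 3$, or that $k$ is sufficiently large in terms
of $s$. Then the family is complete. In particular, it dominates an irreducible
component of the moduli scheme of canonically polarized manifolds.
\item[c)] The $F \in T(\bbZ)$ for which $X_F$ is smooth and locally soluble
have a density $\delta > 0$. Those for which $X_F$ violates the Hasse principle
have lower density at least
\[
(1 - 2^{\,n+10-s}) \cdot \delta .
\]
\end{itemize}
\end{theo}

For example, take $n = 2$. For $s = 16$, at least $15/16$ of the locally
soluble surfaces in the family have no rational point, and for $s = 24$ more
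than $99.9\,\%$. On the other hand, $W_\bbQ$ is a rational variety, and the
members that do have a rational point are Zariski dense as well
(Remark~\ref{rem_points}).

Our second result concerns arbitrary base fields.

\begin{theo}
\label{theo2}
Suppose that $k$ is sufficiently large in terms of $s$, and let $K$ be a number
field. Then the $F \in T(\calO_K)$ for which $X_F$ has geometric Picard rank
one and violates the Hasse principle over $K$ have positive lower density. The
corresponding points are Zariski dense in an irreducible component of the
moduli scheme.
\end{theo}

Zariski density statements of this kind go back to A.-S.~Elsenhans and
J.~Jahnel \cite{EJ}, who treated cubic surfaces.

\begin{rem}[The method]
The scheme $W$ is a quotient by $\PGL_2$, and it carries a smooth conic bundle
outside a subset $B$ of large codimension. Over every real point outside $B$,
the conic is empty. For most $F$, the reduction of $X_F$ contains no
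$\bbF_{\!p}$-rational point of $B$ for any prime $p$, even though $X_F$ has
primes of bad reduction. Then only the real place contributes to the
Brauer-Manin sum.

Several ingredients are taken from earlier work. To cut a quotient by
hypersurfaces that miss the non-free locus is the construction of Godeaux and
Serre \cite{Se1}. Brauer classes on loci of quadrics of given rank occur in the
work of M.~Artin and D.~Mumford \cite{AM} and of J.\,C.~Ottem and J.\,V.~Rennemo
\cite{OR}. Such classes are evaluated at the real place, through the
definiteness of a quadratic form, in \cite{HV} and, for weak approximation,
in~\cite{HHLV}. The use of $E_8$ to combine definiteness with good reduction at
all primes follows K.~Buzzard's example \cite{Bu} of a smooth proper
$\bbZ$-scheme without a section. The sieve is due to T.~Ekedahl~\cite{Ek}.
\end{rem}

\begin{rem}[Limitations]
We prove nothing about hypersurfaces in projective space. For those of
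dimension at least three, the known failures of the Hasse principle are
conditional, cf.~\cite{SW}. Moreover, in a fixed family, our Brauer class does
not obstruct $100\,\%$ of the locally soluble members
(Remark~\ref{rem_sharp}).
\end{rem}

\section{A family of complete intersections}

Let $\calS$ be a locally free module of rank three. An element
$M \in \Sym^2 \calS$ is a ternary quadratic form on $\calS^\vee$. It has a
half-discriminant $\operatorname{disc}(M) \in (\Lambda^3 \calS)^{\otimes 2}$,
normalized in such a way that $q_0 := x_1x_2 - x_3^2$ has half-discriminant one.
Over an algebraically closed field of any characteristic,
$\operatorname{disc}(M) \neq 0$ means that the conic $M = 0$ is smooth.
Otherwise, $M$ is a product of two linear forms.

Let $G := \SO(q_0) \cong \PGL_2$, a smooth group scheme over $\bbZ$. It acts on
the triples $(v_1,v_2,v_3)$ by linear substitutions and leaves $M$ and $P$
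invariant. The equations (\ref{eq_Z}) say that
\begin{equation}
\label{eq_lambda}
e(\xi_1v_1 + \xi_2v_2 + \xi_3v_3) = \lambda \cdot (\xi_3^2 - 4\xi_1\xi_2),
\qquad \text{for } \lambda := e(v_3).
\end{equation}
The form on the right is, up to sign, the adjoint of $q_0$. Hence, $Z$ is
$G$-stable and $\lambda$ is $G$-invariant. We let $\bbG_m$ act on the triples
by scalars. Then $M$, $P$, and $\lambda$ have the weights $2$, $3$, and $2$.
Put
\[
W^\circ := W \cap \{P \neq 0\}
\qquad \text{and} \qquad
B := W \setminus W^\circ .
\]

\begin{prop}
\label{prop_W}
\leavevmode
\begin{itemize}
\item[a)] $Z^\circ$ is smooth over $\bbZ$, of relative dimension $3s-5$. The
scheme $Z_\bbC$ is a normal and integral complete intersection.
\item[b)] $Z^\circ \to W^\circ$ is a torsor under $G \times \bbG_m$. In
particular, $W^\circ$ is smooth over $\bbZ$, of relative dimension $m$.
\item[c)] The equation $\lambda = 0$ defines a smooth, geometrically
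irreducible divisor $\Delta \subset W^\circ_\bbQ$. By sending a triple to its
span, $W^\circ_\bbQ \setminus \Delta$ is identified with the variety of the
non-degenerate three-dimensional subspaces of $E_\bbQ$.
\item[d)] At every geometric point of $B$, the form $M$ is non-zero and a
product of two linear forms. In particular, the fibers of $B$ have dimension at
most $2s-2$.
\end{itemize}
\end{prop}

\begin{proof}
a) Consider the morphism that sends a triple to the ternary form
$e(\sum \xi_iv_i)$. Its differential sends $(w_1,w_2,w_3)$ to the form with the
coefficients $(v_i,w_i)$ and $(v_i,w_j) + (v_j,w_i)$. As $E$ is unimodular, the
nine products $(v_i,w_j)$ may be prescribed freely when the $v_i$ are linearly
independent. So the morphism is smooth there. By (\ref{eq_lambda}), it follows
that $\lambda \colon Z^\circ \to \Ab^1_\bbZ$ is smooth of relative dimension
$3s-6$.

The linearly dependent triples form a variety of dimension $2s+2 \leq 3s-7$.
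Thus $Z_\bbC$, being given by five equations, is a complete intersection that
is regular in codimension one. It is therefore normal. Since it is a cone, it
is connected.
\smallskip

b) Let $Q$ be the scheme of the pairs $(M,P)$ such that $P$ generates
$\Lambda^3\calS$ for a subbundle $\calS \subset E$ of rank three,
$M \in \Sym^2\calS$, and $\operatorname{disc}(M) = P^{\otimes 2}$. By the
Pl\"ucker embedding, $Q$ is closed in
$\Sym^2 E \times (\Lambda^3 E \setminus \{0\})$.

Every ternary form with invertible half-discriminant is isomorphic to $q_0$,
locally in the fppf topology \cite[Appendix~C]{Co}. Hence, $\calS$ locally has
a basis such that $M = v_1v_2 - v_3^2$. Then
$v_1 \wedge v_2 \wedge v_3 = \zeta P$ with $\zeta^2 = 1$, and multiplying the
basis by $\zeta$ removes this factor. Consequently, the linearly independent
triples form a $G$-torsor over $Q$. Their $G$-stable closed subscheme $Z^\circ$
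descends to a closed subscheme of~$Q$.

On $Q$, both $M$ and $P$ vanish nowhere, and their weights are coprime. So
$\bbG_m$ acts freely, and $Z^\circ/(G \times \bbG_m)$ is a closed subscheme of
$\Pb \cap \{P \neq 0\}$. By the definition of $W$, this is $W^\circ$.
\smallskip

c) The smoothness of $\Delta$ was shown in a). The triples with $\lambda = 0$
are the bases of the totally isotropic subspaces of dimension three. By Witt's
theorem, they form a single orbit under the connected group $\SO(E_\bbC)$.

A non-degenerate three-dimensional subspace of $E_\bbC$ has bases that satisfy
(\ref{eq_lambda}). They form a single orbit under the group of similitudes,
which is $G \times \bbG_m$. So the morphism in question is a bijection between
smooth varieties in characteristic zero, and hence an isomorphism.
\smallskip

d) A geometric point of $B$ is a specialization of a point of $W^\circ$, along
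some valuation ring $O$. After enlarging $O$, we may represent the latter by a
pair $(M,P)$ with coordinates in $O$ and non-zero reduction. The corresponding
subspace extends to a direct summand $\calS \subset E \otimes O$. Then
$M \in \Sym^2\calS$, $P \in \Lambda^3\calS$, and
$\operatorname{disc}(M) = P^{\otimes 2}$. Since $P$ reduces to zero, the
reduction of $M$ is non-zero and has half-discriminant zero.
\end{proof}

The torsor defines line bundles $\calO(j)$ on $W^\circ$, for $j \in \bbZ$.
Every monomial of weight divisible by six is a product of monomials of weight
six. Hence, the latter define a closed embedding
$\Pb \hookrightarrow \Pb^N_\bbZ$, for some $N$ that depends only on $s$. The
forms of weight $d$ are the restrictions of the forms of degree $k$ on~$\Pb^N$.

\begin{lem}
\label{lem_jets}
Let $L$ be a field and let $w \neq w'$ be points of $W^\circ(L)$. Then the
values and the first derivatives along $W^\circ_L$ of a form of weight $d$ may
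be prescribed arbitrarily and simultaneously at $w$ and $w'$.
\end{lem}

\begin{proof}
It suffices to show this on $\Pb^N_L$. Choose coordinates $y_0,\ldots,y_N$ such
that $w$ and $w'$ are the first two coordinate points. The two $1$-jets of a
form are then given by the coefficients of the monomials $y_0^{k-1}y_i$ and
$y_1^{k-1}y_i$. As $k \geq 3$, these monomials are pairwise distinct.
\end{proof}

We call a point of $X_F \cap W^\circ$ \emph{transversal} if the differentials
of $F_1,\ldots,F_r$ along the fiber of $W^\circ$ are linearly independent at
that point. Let $U \subset T_\bbQ$ be the set of all $F$ such that
$X_F \cap B = \emptyset$ and all points of $X_F$ are transversal. It is open, as
$W$ is proper. Since $r > 2s-2$, Proposition~\ref{prop_W}.d) and Bertini's
theorem show that it is non-empty. Over $U$, the $X_F$ form a smooth projective
family of relative dimension~$n$.

\begin{rem}
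\label{rem_points}
By Proposition~\ref{prop_W}.c), $W_\bbQ$ is birational to a Gra\ss mannian. The
pairs $(w,F)$ with $w \in X_F \cap W^\circ_\bbQ$ form a vector bundle over
$W^\circ_\bbQ$ that dominates $T_\bbQ$. Thus, the $F \in U(\bbQ)$ with
$X_F(\bbQ) \neq \emptyset$ are Zariski dense in~$T_\bbQ$.
\end{rem}

\section{A conic bundle and its Brauer class}

The vectors $v_1$, $v_2$, and $v_3$ span a subbundle
$\calS \subset E \otimes \calO_{W^\circ}$. The equation $M = 0$ defines a
family of conics over $W^\circ$ that is smooth, including in characteristic
two. Let
\[
\alpha \in \Br(W^\circ)
\]
be its Brauer class. For a place $\nu$ of a number field $K$, the local
evaluation map
$\ev_{\alpha,\nu} \colon W^\circ(K_\nu) \to \frac12\bbZ/\bbZ$ is locally
constant. It takes the value $0$ at $w$ if and only if the conic over $w$ has a
$K_\nu$-rational point.

For a prime ideal $\frakp \subset \calO_K$ with completion $\calO_\frakp$ and
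residue field $\bbF_{\!\frakp}$, let us call $F \in T(\calO_\frakp)$
\emph{admissible} if $X_F(\bbF_{\!\frakp}) \cap B(\bbF_{\!\frakp}) = \emptyset$.
This does not require $X_F$ to have good reduction.

\begin{prop}
\label{prop_ev}
Let $K$ be a number field.
\begin{itemize}
\item[a)] If $\nu$ is a real place, then $\ev_{\alpha,\nu}$ is constant of
value $\frac12$ on $W^\circ(K_\nu)$.
\item[b)] If $F \in T(\calO_\frakp)$ is admissible, then
$X_F(K_\frakp) \subset W^\circ(K_\frakp)$, and $\ev_{\alpha,\frakp}$ vanishes on
$X_F(K_\frakp)$.
\item[c)] For every $\frakp$, the map $\ev_{\alpha,\frakp}$ takes both values
on $W^\circ(K_\frakp)$.
\end{itemize}
\end{prop}

\begin{proof}
a) By (\ref{eq_lambda}), the restriction of $e$ to $\calS$ is a scalar multiple
of the adjoint form of $M$. At a real point, this restriction is positive
definite. So the adjoint of $M$ is definite, and hence so is $M$.
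\smallskip

b) As $W$ is proper, a point of $X_F(K_\frakp)$ extends to a point of
$X_F(\calO_\frakp)$. By admissibility, this lies in $W^\circ(\calO_\frakp)$. A
smooth conic over $\calO_\frakp$ has a rational point.
\smallskip

c) The quadratic space $E \otimes K_\frakp$ has Witt index at least
$(s-4)/2 \geq 3$. It therefore contains every non-degenerate ternary quadratic
space. By Proposition~\ref{prop_W}.c), each such subspace defines a point of
$W^\circ(K_\frakp)$. The conic over this point is the dual of the conic $e = 0$
in that subspace. It remains to choose one isotropic and one anisotropic
subspace.
\end{proof}

\begin{rem}
Over $\bbQ$, the resulting obstruction has a classical meaning. Suppose that
$F \in T(\bbZ)$ is admissible at all primes. A rational point of $X_F$ would
extend to a point of $W^\circ(\bbZ)$. It would thus provide a definite integral
ternary quadratic form of half-discriminant $\pm1$, and no such form exists.
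\end{rem}

\section{Topology, Picard rank, and deformations}

\begin{lem}
\label{lem_top}
The manifold $W^\circ(\bbC)$ is simply connected, and its second Betti number
is at most one.
\end{lem}

\begin{proof}
By Proposition~\ref{prop_W}.c), the complement of $\Delta$ is the complex
homogeneous space $\SO_s/\mathrm{S}(\mathrm{O}_3 \times \mathrm{O}_{s-3})$.
This is homotopy equivalent to the Gra\ss mannian of the three-dimensional
subspaces of $\bbR^s$. So its fundamental group has order two, and its second
Betti number is zero. As $\Delta$ is smooth and connected, the Gysin sequence
yields the second assertion.

The hypersurface $\lambda = 1$ in $Z^\circ_\bbC$ is homogeneous under
$\SO(E_\bbC)$, and hence connected. Its quotient by $G$ is a connected double
covering of $W^\circ_\bbC \setminus \Delta$, and therefore the universal
covering. It is obtained by extracting a square root of the section $\lambda$
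of $\calO(2)$, which has a simple zero along $\Delta$. Thus, a small loop
around $\Delta$ generates the fundamental group of the complement. This group
surjects onto $\pi_1(W^\circ(\bbC))$, where the loop becomes trivial.
\end{proof}

\begin{prop}
\label{prop_top}
\leavevmode
\begin{itemize}
\item[a)] For $F \in U(\bbC)$, the manifold $X_F$ is connected and simply
connected. If $n \geq 3$, then its second Betti number is one.
\item[b)] Its canonical sheaf is $\calO(\kappa)$, for
$\kappa := rd - 3s + 10$. This sheaf is ample and has a non-zero section.
\item[c)] Let $K$ be a number field. Then
$\Pic(X_{F,\overline{K}}) \cong \bbZ$ for all $F \in U(K)$ outside a thin set.
\end{itemize}
\end{prop}

\begin{proof}
a) All members over $U(\bbC)$ are diffeomorphic, so we may suppose $F$ to be
general. Then $X_F$ is a general linear section of the smooth quasi-projective
variety $W^\circ_\bbC$, in a Veronese embedding. By the Lefschetz theorem of
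Goresky and MacPherson \cite[Part~II, Section~1.2]{GM}, the map
$\pi_i(X_F) \to \pi_i(W^\circ(\bbC))$ is bijective for $i < n$ and surjective
for $i = n$. Now apply Lemma~\ref{lem_top}.
\smallskip

b) Being a complete intersection of five quadrics in $\Ab^{3s}$, the variety
$Z^\circ_\bbC$ carries a volume form of weight $3s-10$. As $G$ has no
non-trivial character, the canonical sheaf of $W^\circ_\bbC$ is
$\calO(10-3s)$. The formula follows by adjunction. Since $\kappa \geq 2$, and
neither $M$ nor $P$ vanishes at a point of $X_F$, some monomial of weight
$\kappa$ is non-zero on~$X_F$.
\smallskip

c) By a), the Picard group is free of finite rank, and there is nothing more to
prove for $n \geq 3$. For $n = 2$, we follow T.~Terasoma \cite{Te}.

General forms $F_1,\ldots,F_{r-1}$ define a smooth projective threefold in
$W^\circ_\bbC$, because $r-1 > 2s-2$. By the argument in a), its second Betti
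number is one. Let $F_r$ vary. The vanishing cohomology of $X_F$ is then the
orthogonal complement $H \subset H^2(X_F,\bbQ_\ell(1))$ of the hyperplane
class. By Lefschetz theory, the monodromy acts irreducibly on $H$
\cite[Section~3.2]{Vo}. A fortiori, so does $\pi_1(U_K)$.

For $F \in U(K)$ outside a thin set, the absolute Galois group of $K$ has the
same image in $\operatorname{GL}(H)$ as $\pi_1(U_K)$
\cite[Section~10.6]{Se2}. The divisor classes in $H$ span a Galois-stable
subspace. This subspace is proper, as $h^{2,0}(X_F) > 0$ by b). Hence, it is
zero.
\end{proof}

For the deformations, we need the following theorem of M.~Van den Bergh on
modules of covariants \cite{VdB1,VdB2}, which we state in the case at hand.

\begin{fac}
\label{fac_CM}
Let $S$ be the coordinate ring of the sum of $s \geq 3$ copies of the adjoint
representation of $\SL_2(\bbC)$. Then, for even $\mu$ with
$0 \leq \mu < 2s-2$, the module $(\Sym^\mu \bbC^2 \otimes S)^{\SL_2}$ is
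Cohen-Macaulay of dimension $3s-3$ over $S^{\SL_2}$.
\end{fac}

\begin{prop}
\label{prop_def}
Suppose that $n \geq 3$, or that $k$ is sufficiently large in terms of $s$.
Then, for general $F \in U(\bbC)$, the Kodaira-Spencer map of the family is
surjective at $F$.
\end{prop}

\begin{proof}
We work over $\bbC$ and write $X := X_F$. Let $V$ be the three-dimensional
representation of $G$. It is self-dual and isomorphic to the adjoint
representation. Let $V_5$ be the five-dimensional summand of $\Sym^2 V$, and
denote the projection to it by $[\,\cdot\,]$. In an orthonormal basis of
$E_\bbC$, a triple becomes a point $(u_1,\ldots,u_s) \in V^s$, and the
equations (\ref{eq_Z}) read
\[
\textstyle \sum_{i=1}^s [u_i^2] = 0 \in V_5 .
\]
Let $R$ be the graded coordinate ring of $Z$. By the first fundamental theorem
of invariant theory for $\SO_3$, the ring $A := R^G$ is generated by the
coordinates of $M$ and $P$. Thus, $W = \Proj A$. For a representation $L$ of
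$G$, put $R_L := (L \otimes R)^G$ and let $\calL$ be the associated vector
bundle on $W^\circ$.
\smallskip

\noindent
\emph{First step.} Let $L$ be one of $\bbC$, $V$, and $V_5$. Then, for all
$j \in \bbZ$,
\begin{equation}
\label{eq_van}
\begin{split}
H^0(X,\calL(j)) &= \big(R_L/(F_1,\ldots,F_r)R_L\big)_j \quad \text{and} \\
H^i(X,\calL(j)) &= 0 \quad \text{for } 0 < i < n.
\end{split}
\end{equation}

Indeed, $R$ has a Koszul resolution with the terms $\Lambda^i V_5 \otimes S$,
for $0 \leq i \leq 5$. Tensor it with $L$ and take invariants. The highest
$\SL_2$-weights in $L \otimes \Lambda^i V_5$ are at most $4 + 6 < 2s-2$. By
Fact~\ref{fac_CM}, we obtain a resolution of $R_L$ of length five by modules of
depth $3s-3$. Hence, $R_L$ has depth $3s-8 = \dim A$.

The forms $F_1,\ldots,F_r$ are part of a system of parameters of $A$. So they
form a regular sequence on $R_L$, and the quotient has depth $n+1$. The usual
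comparison of local cohomology with sheaf cohomology gives (\ref{eq_van}).
\smallskip

\noindent
\emph{Second step.} Reduction to an injectivity statement.

By (\ref{eq_van}), every section of the normal bundle $\calO_X(d)^r$ arises from
a variation of $F$. It therefore suffices to prove that
$H^1(X,\calT_{W^\circ}|_X) = 0$. By Proposition~\ref{prop_W}, the tangent
bundle $\calT_{W^\circ}$ is the middle homology of the complex
\[
\calO \oplus \calV \stackrel{\varphi}{\longrightarrow} \calV(1)^s
\stackrel{\psi}{\longrightarrow} \calV_5(2).
\]
Here, $\varphi$ is the infinitesimal action of $\bbG_m \times G$, which is
injective on each fiber, and $\psi(w_1,\ldots,w_s) = 2\sum [u_iw_i]$ is
surjective. Put $\calK := \ker \psi|_X$.

The covariants of degree two with values in $V_5$ are spanned by the
$[u_iu_j]$. Together with (\ref{eq_van}), this shows that $\psi$ is surjective
on global sections over $X$. As $H^1(X,\calV(1)) = 0$, we find that
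$H^1(X,\calK) = 0$. Consequently, $H^1(X,\calT_{W^\circ}|_X)$ embeds into the
kernel of
\begin{equation}
\label{eq_H2}
H^2(X,\calO \oplus \calV) \longrightarrow H^2(X,\calV(1))^s .
\end{equation}
For $n \geq 3$, the group on the left is zero by (\ref{eq_van}), and the proof
is complete.
\smallskip

\noindent
\emph{Third step.} The map (\ref{eq_H2}) is injective for $n = 2$.

Let $C$ be the cokernel of the homomorphism $R_V(-1)^s \to A \oplus R_V$ given
by the transpose of $\varphi$. This is a finitely generated graded $A$-module
that depends only on $s$. By Serre duality and (\ref{eq_van}), we have to show
that
\begin{equation}
\label{eq_C}
\big(C/(F_1,\ldots,F_r)C\big)_\kappa = 0.
\end{equation}
This is an open condition on $F \in T(\bbC)$. So it suffices to verify it for a
single $F$, which need not lie in $U$.

The module $C$ is supported on the locus $P = 0$. By
Proposition~\ref{prop_W}.d), its dimension is at most $2s-1$. Choose
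$g_1,\ldots,g_{2s-1} \in A_6$ such that $C/(g_1,\ldots,g_{2s-1})C$ has finite
length. Then, over $\bbC[g_1,\ldots,g_{2s-1}]$, the module $C$ is generated in
degrees at most $c$, for some $c$ independent of $k$. Hence,
$C/(g_1^k,\ldots,g_{2s-1}^k)C$ vanishes in all degrees greater than
$c + (2s-1)d$.

On the other hand, $r = 3s-11 \geq 2s+5$. For large $k$, the number
$\kappa = rd-3s+10$ therefore exceeds $c + (2s-1)d$. Thus, (\ref{eq_C}) holds
for $F = (g_1^k,\ldots,g_{2s-1}^k,0,\ldots,0)$.
\end{proof}

\section{Local densities}

In this section, $K$ is a number field, $\frakp \subset \calO_K$ is a prime
ideal, and $q := \#\bbF_{\!\frakp}$. We give $T(\calO_\frakp)$ its Haar
probability measure. It is essential for Theorem~\ref{theo1}.c) that the
constants below are absolute and that $q = 2$ is allowed.

\begin{lem}
\label{lem_count}
One has
\[
\#B(\bbF_{\!q}) \leq \tfrac83\, q^{2s-2}
\qquad \text{and} \qquad
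\#W^\circ(\bbF_{\!q}) \geq \tfrac9{10}\, q^m .
\]
\end{lem}

\begin{proof}
By Proposition~\ref{prop_W}.d), a point of $B(\bbF_{\!q})$ is determined by the
two linear factors of $M$. They form an effective zero-cycle of degree two on
$\Pb^{s-1}_{\bbF_{\!q}}$. The zeta function of projective space shows that the
number of such cycles is
\[
\sum_{0 \leq i \leq j \leq s-1} q^{i+j}
\;\leq\; \frac{q^{2s-2}}{(1-q^{-1})(1-q^{-2})}
\;\leq\; \tfrac83\, q^{2s-2}.
\]

For the second inequality, let $f$ be a quadratic polynomial in $a$ variables
over $\bbF_{\!q}$ whose polar form has rank at least $b$. For a non-trivial
additive character $\chi$, squaring the sum shows that
$|\sum_x \chi(f(x))| \leq q^{a-b/2}$. Hence, $f$ has at least
$q^{a-1} - q^{a-b/2}$ zeros.

We count the points of $Z^\circ(\bbF_{\!q})$ by choosing one vector after the
other. There are at least $q^{s-1} - q^{s/2} - 1$ vectors $v_1 \neq 0$ with
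$e(v_1) = 0$. For each of them, there are $q^{s-1} - q$ vectors $v_3$ that are
orthogonal to $v_1$ and not proportional to it. The two linear equations for
$v_2$ then define an affine space of dimension $s-2$, on which the polar form of
$e$ has rank at least $s-4$. This leaves at least $q^{s-3} - q^{s/2} - q^2$
choices for $v_2$ outside the span of $v_1$ and $v_3$.

As $s \geq 16$, the product of the three numbers is at least
$\frac9{10} q^{3s-5}$. Each fiber of
$Z^\circ(\bbF_{\!q}) \to W^\circ(\bbF_{\!q})$ has at most
$(q^3-q)(q-1) < q^4$ elements.
\end{proof}

\begin{prop}
\label{prop_local}
Let $\sigma_\frakp$ be the measure of the set of all $F \in T(\calO_\frakp)$
such that $X_F(K_\frakp) \neq \emptyset$. Let $\sigma'_\frakp$ be the measure of
the subset of those that are, in addition, admissible. Then
\begin{itemize}
\item[a)] $\sigma_\frakp \geq 1 - 2q^{-n} \geq \frac12$,
\item[b)]
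$\sigma'_\frakp/\sigma_\frakp \geq 1 - \frac{16}3\, q^{\,n+7-s} \geq \frac23$.
\end{itemize}
In particular, $\prod_\frakp \sigma_\frakp$ and $\prod_\frakp \sigma'_\frakp$
are positive.
\end{prop}

\begin{proof}
a) Choose $F \in T(\bbF_{\!q})$ uniformly at random. For
$w \in W^\circ(\bbF_{\!q})$, consider the event that $w$ is a transversal point
of $X_F$. By Lemma~\ref{lem_jets}, these events are pairwise independent, and
each has probability
\[
q^{-r} \prod_{j=n+1}^{m} (1-q^{-j}) \;\geq\; \tfrac34\, q^{-r}.
\]
By Lemma~\ref{lem_count}, the number of transversal $\bbF_{\!q}$-rational points
has expectation $\mu \geq \frac{27}{40} q^n > \frac12 q^n$. Its variance is at
most $\mu$. According to Chebyshev's inequality, it is zero with probability at
most $1/\mu < 2q^{-n}$. A transversal point lifts to a $K_\frakp$-rational
point, by Hensel's lemma.
\smallskip

b) A given point of $B(\bbF_{\!q})$ lies on $X_F$ with probability $q^{-r}$.
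Therefore,
\[
\sigma_\frakp - \sigma'_\frakp \;\leq\; \tfrac83\, q^{2s-2-r}
\;=\; \tfrac83\, q^{\,n+7-s}.
\]
Divide by $\sigma_\frakp \geq \frac12$ and recall that $n+7-s \leq -4$.
\end{proof}

To pass from local to global densities, we need the exceptional reductions at
the large primes to lie in codimension two.

\begin{prop}[Large primes]
\label{prop_large}
There is a closed subscheme $Y \subset T$, with $Y_\bbQ$ of codimension at least
two in $T_\bbQ$, that has the following property. For all but finitely many
$\frakp$, every $F \in T(\calO_\frakp)$ whose reduction is not in $Y$ is
admissible and satisfies $X_F(K_\frakp) \neq \emptyset$.
\end{prop}

\begin{proof}
Let $I_1$ be the scheme of the pairs $(F,w)$ with $w \in X_F \cap B$. Its
generic fiber has dimension at most $D + 2s - 2 - r \leq D-2$. Let $I_2$ be the
scheme of the triples $(F,w,w')$ such that $w \neq w'$ are non-transversal
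points of $X_F \cap W^\circ$. At each of the two points, this is a condition of
codimension $r + (n+1) = m+1$ on the $1$-jet of $F$. By Lemma~\ref{lem_jets},
the generic fiber of $I_2$ has dimension at most $D + 2m - 2(m+1) = D-2$.

Let $Y$ be the closure in $T$ of the images of these two generic fibers. The
images of $I_1$ and $I_2$ are constructible. So, apart from finitely many
residue characteristics, they are contained in $Y$. Excluding finitely many
more, we may assume that $W_{\bbF_{\!q}}$ is geometrically irreducible.

Now let $F \in T(\bbF_{\!q}) \setminus Y(\bbF_{\!q})$. Then $X_F$ is contained in
$W^\circ$ and has at most one non-transversal geometric point. So it is a local
complete intersection of dimension $n \geq 2$ with at most one singular point,
and hence geometrically normal. It is geometrically connected, being the
intersection of an irreducible projective variety of dimension $m$ with $r < m$
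hypersurfaces \cite[Theorem~2.1]{FL}. Thus, $X_F$ is geometrically integral, of
fixed dimension and bounded degree in $\Pb^N$. By the Lang-Weil estimates
\cite{LW}, it has at least two $\bbF_{\!q}$-rational points as soon as $q$ is
large. One of them is transversal, and Hensel's lemma applies.
\end{proof}

\section{The main result}

We use Ekedahl's sieve \cite{Ek} in the form given in \cite[Section~9]{PS} for
$\bbQ$ and in \cite[Section~3]{BBL} for number fields.

\begin{fac}
\label{fac_sieve}
Let $K$ be a number field and $Y \subset \Ab^D_{\calO_K}$ a closed subscheme
whose generic fiber has codimension at least two. Let
$\Omega_\infty \subset (K \otimes \bbR)^D$ be bounded, and let
$\Omega_\frakp \subset \calO_\frakp^D$ be given for every $\frakp$. Suppose that
each of these sets has positive measure and a boundary of measure zero. Suppose
further that, for almost all $\frakp$, the set $\Omega_\frakp$ contains every
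point whose reduction is not in $Y$.

Then the proportion of the points of $\calO_K^D \cap t\Omega_\infty$ that lie in
$\Omega_\frakp$ for all $\frakp$ tends, for $t \to \infty$, to the product of
the measures of the $\Omega_\frakp$.
\end{fac}

For every place $\nu$, the set of all $F$ with $X_F(K_\nu) \neq \emptyset$ is
semialgebraic, by real or $p$-adic quantifier elimination. Its boundary
therefore has measure zero. Admissibility at $\frakp$ is a congruence condition.

Let $\Omega_\infty$ be the set of the $F \in T(K \otimes \bbR)$ of height at
most one such that $X_F$ has points at all Archimedean places. This set has
non-empty interior. Indeed, $W^\circ(\bbR) \neq \emptyset$ by
Proposition~\ref{prop_W}.c). By Lemma~\ref{lem_jets}, some $X_F$ has a
transversal real point, and such a point persists under small changes of $F$.
Since $X_F$ does not change when $F$ is scaled, $t\Omega_\infty$ is the
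corresponding set of points of height at most~$t$.

\begin{proof}[Proof of Theorem~\ref{theo1}]
a) This is Proposition~\ref{prop_top}. Note that a thin set has density zero
\cite[Section~13.1]{Se2}. In particular, this is true for the complement
of~$U$.
\smallskip

b) By Proposition~\ref{prop_def} and the completeness theorem of Kodaira and
Spencer \cite{KS}, every small deformation of a general $X_F$ is again a member
of the family. Hence, the image of $U(\bbC)$ in the moduli scheme contains a
neighbourhood of one of its points. As $U$ is irreducible, the closure of the
image is an irreducible component.
\smallskip

c) \emph{First step.} Two densities.

By Proposition~\ref{prop_large}, Fact~\ref{fac_sieve} applies to both systems
of local conditions in Proposition~\ref{prop_local}. So the $F \in T(\bbZ)$ for
which $X_F$ is locally soluble have density
$\delta = \sigma_\infty \prod_p \sigma_p > 0$, where
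$\sigma_\infty := 2^{-D} \operatorname{vol}(\Omega_\infty)$. Those that are,
moreover, admissible at every prime have density
$\delta' = \sigma_\infty \prod_p \sigma'_p$. Restricting to $F \in U$ changes
neither density.
\smallskip

\noindent
\emph{Second step.} The obstruction.

Let $F \in T(\bbZ) \cap U(\bbQ)$ be admissible at every prime, and assume that
there is a point $x \in X_F(\bbQ)$. By Proposition~\ref{prop_ev}, the class
$x^*\alpha \in \Br(\bbQ)$ has invariant $\frac12$ at the real place and
invariant $0$ at all primes. This contradicts the reciprocity law. Thus, the
counterexamples to the Hasse principle have lower density at least $\delta'$.
\smallskip

\noindent
\emph{Third step.} Comparison of the densities.

Put $a := s-n-7 \geq 4$. Since $\sum_{j \geq 2} j^{-4} < \frac1{12}$, one has
\[
\sum_p p^{-a} \;\leq\; 2^{4-a} \sum_p p^{-4} \;<\; \tfrac43 \cdot 2^{-a}.
\]
Proposition~\ref{prop_local}.b) now yields
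\[
\frac{\delta'}{\delta}
\;\geq\; 1 - \frac{16}3 \sum_p p^{-a}
\;>\; 1 - 8 \cdot 2^{-a}
\;=\; 1 - 2^{\,n+10-s}. \qedhere
\]
\end{proof}

\begin{rem}
If $\Pic(X_{F,\overline\bbQ}) \cong \bbZ$, then
$H^1(\bbQ,\Pic(X_{F,\overline\bbQ})) = 0$, so that every algebraic Brauer class
on $X_F$ is constant. For almost all of our counterexamples, the obstruction is
therefore purely transcendental.
\end{rem}

\begin{rem}
\label{rem_sharp}
By Proposition~\ref{prop_ev}.c) and Lemma~\ref{lem_jets}, there is a ball in
$T(\bbZ_2)$ on which $X_F$ has transversal $\bbQ_2$-rational points with both
values of $\ev_{\alpha,2}$. Use this ball as the local condition at $2$ in
Fact~\ref{fac_sieve}. It follows that $\alpha$ gives no obstruction for a
positive proportion of the locally soluble members. Hence, for this class, the
proportion in Theorem~\ref{theo1}.c) can approach one only in the limit.
\end{rem}

\section{Zariski density over an arbitrary number field}

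If $K$ has an even number of real places, then their contributions cancel. In
that case, we let one finite prime supply the obstruction.

\begin{lem}
\label{lem_half}
Suppose that $k \geq N$. Let $K$ be a number field and
$\frakq \subset \calO_K$ a prime ideal. Then there is a ball
$\Omega_\frakq \subset T(\calO_\frakq)$ such that, for all
$F \in \Omega_\frakq$, the set $X_F(K_\frakq)$ is non-empty and contained in
$W^\circ(K_\frakq)$, and $\ev_{\alpha,\frakq}$ is constant of value $\frac12$
on it.
\end{lem}

\begin{proof}
By Proposition~\ref{prop_ev}.c), there is a point $w \in W^\circ(K_\frakq)$ with
$\ev_{\alpha,\frakq}(w) = \frac12$. Let $O \subset W^\circ(K_\frakq)$ be an open
neighbourhood of $w$ on which $\ev_{\alpha,\frakq}$ is constant.

Choose linear forms $y_1,\ldots,y_N$ on $\Pb^N_{K_\frakq}$ whose only common
zero is $w$. Choose a field extension $L/K_\frakq$ of degree $k$ and elements
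$\theta_1,\ldots,\theta_N \in L$ that are linearly independent over $K_\frakq$.
Then the form
\[
F_1^0 := \operatorname{Norm}_{L/K_\frakq}(\theta_1y_1 + \cdots + \theta_Ny_N)
\]
has degree $k$, and $w$ is its only $K_\frakq$-rational zero. The set
$W(K_\frakq) \setminus O$ is compact. Hence, $X_F(K_\frakq) \subset O$ for all
$F$ in a neighbourhood of $F^0 := (F_1^0,0,\ldots,0)$.

The point $F^0$ lies in the linear space of the tuples that vanish at $w$. By
Lemma~\ref{lem_jets}, those for which $w$ is transversal are dense in this
space. Choose one of them close to $F^0$. By the implicit function theorem,
$X_F(K_\frakq) \neq \emptyset$ for all $F$ in a small ball around it. Finally,
scale the ball so that it is contained in $T(\calO_\frakq)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo2}]
Let $k \geq N$ be so large that Proposition~\ref{prop_def} applies. For every
prime ideal $\frakp$, let $\Omega_\frakp$ be the set of the admissible
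$F \in T(\calO_\frakp)$ with $X_F(K_\frakp) \neq \emptyset$. If the number of
real places of $K$ is even, then choose one prime ideal $\frakq$ and replace
$\Omega_\frakq$ by the ball from Lemma~\ref{lem_half}.

By Propositions~\ref{prop_local} and~\ref{prop_large} and
Fact~\ref{fac_sieve}, the $F \in T(\calO_K)$ that lie in all the sets
$\Omega_\frakp$, and for which $X_F$ has points at all Archimedean places, have
positive density. We discard a thin set, which has density zero. By
Proposition~\ref{prop_top}.c), we may thus assume that $F \in U(K)$ and that
$X_F$ has geometric Picard rank one.

Each such $X_F$ is locally soluble. By Proposition~\ref{prop_ev} and
Lemma~\ref{lem_half}, all local evaluation maps of $\alpha$ are constant on it,
and the value $\frac12$ is taken at an odd number of places. The reciprocity
law implies that $X_F(K) = \emptyset$.

A set of positive density is Zariski dense in $T_K$. By
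Theorem~\ref{theo1}.b), its image is Zariski dense in an irreducible component
of the moduli scheme.
\end{proof}

\begin{thebibliography}{HHLV}

\bibitem[AM]{AM} M.~Artin and D.~Mumford, \emph{Some elementary examples of
unirational varieties which are not rational}, Proc. London Math. Soc.
\textbf{25} (1972), 75--95.

\bibitem[Bh1]{Bh1} M.~Bhargava, \emph{Most hyperelliptic curves over $\bbQ$
have no rational points}, arXiv:1308.0395.

\bibitem[Bh2]{Bh2} M.~Bhargava, \emph{A positive proportion of plane cubics
fail the Hasse principle}, arXiv:1402.1131.

\bibitem[BGW]{BGW} M.~Bhargava, B.\,H.~Gross, and X.~Wang, \emph{A positive
proportion of locally soluble hyperelliptic curves over $\bbQ$ have no point
over any odd degree extension}, J. Amer. Math. Soc. \textbf{30} (2017),
451--493.

\bibitem[Br]{Br} M.~Bright, \emph{Obstructions to the Hasse principle in
families}, Manuscripta Math. \textbf{157} (2018), 529--550.

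\bibitem[BBL]{BBL} M.~Bright, T.\,D.~Browning, and D.~Loughran, \emph{Failures
of weak approximation in families}, Compos. Math. \textbf{152} (2016),
1435--1475.

\bibitem[Bu]{Bu} K.~Buzzard, answer to B.~Poonen's question \emph{Smooth proper
scheme over $\bbZ$}, MathOverflow.

\bibitem[Co]{Co} B.~Conrad, \emph{Reductive group schemes}, in: Autour des
sch\'emas en groupes~I, Panor. Synth\`eses 42/43, Soc. Math. France, 2014,
93--444.

\bibitem[Ek]{Ek} T.~Ekedahl, \emph{An infinite version of the Chinese remainder
theorem}, Comment. Math. Univ. St. Paul. \textbf{40} (1991), 53--59.

\bibitem[EJ]{EJ} A.-S.~Elsenhans and J.~Jahnel, \emph{Cubic surfaces violating
the Hasse principle are Zariski dense in the moduli scheme}, Adv. Math.
\textbf{280} (2015), 360--378.

\bibitem[FL]{FL} W.~Fulton and R.~Lazarsfeld, \emph{Connectivity and its
applications in algebraic geometry}, in: Lecture Notes in Math. 862, Springer,
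1981, 26--92.

\bibitem[GM]{GM} M.~Goresky and R.~MacPherson, \emph{Stratified Morse theory},
Springer, 1988.

\bibitem[Ha]{Ha} D.~Harari, \emph{Obstructions de Manin transcendantes}, in:
Number theory (Paris, 1993--1994), London Math. Soc. Lecture Note Ser. 235,
Cambridge Univ. Press, 1996, 75--87.

\bibitem[HHLV]{HHLV} S.~Hashimoto, K.~Honigs, A.~Lamarche, and I.~Vogt,
\emph{A transcendental Brauer-Manin obstruction to weak approximation on a
Calabi-Yau threefold}, with an appendix by N.~Addington, Res. Number Theory
\textbf{8} (2022).

\bibitem[HV]{HV} B.~Hassett and A.~V\'arilly-Alvarado, \emph{Failure of the
Hasse principle on general $K3$ surfaces}, J. Inst. Math. Jussieu \textbf{12}
(2013), 853--877.

\bibitem[KS]{KS} K.~Kodaira and D.\,C.~Spencer, \emph{A theorem of completeness
for complex analytic fibre spaces}, Acta Math. \textbf{100} (1958), 281--294.

\bibitem[LW]{LW} S.~Lang and A.~Weil, \emph{Number of points of varieties in
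finite fields}, Amer. J. Math. \textbf{76} (1954), 819--827.

\bibitem[OR]{OR} J.\,C.~Ottem and J.\,V.~Rennemo, \emph{Fano varieties with
torsion in the third cohomology group}, J. Reine Angew. Math. \textbf{814}
(2024).

\bibitem[PS]{PS} B.~Poonen and M.~Stoll, \emph{The Cassels-Tate pairing on
polarized abelian varieties}, Ann. of Math. \textbf{150} (1999), 1109--1149.

\bibitem[PV]{PV} B.~Poonen and J.\,F.~Voloch, \emph{Random Diophantine
equations}, in: Arithmetic of higher-dimensional algebraic varieties, Progr.
Math. 226, Birkh\"auser, 2004, 175--184.

\bibitem[SW]{SW} P.~Sarnak and L.~Wang, \emph{Some hypersurfaces in $\Pb^4$ and
the Hasse-principle}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{321}
(1995), 319--322.

\bibitem[Se1]{Se1} J.-P.~Serre, \emph{Sur la topologie des vari\'et\'es
alg\'ebriques en caract\'eristique $p$}, in: Symposium internacional de
topolog\'ia algebraica, Mexico City, 1958, 24--53.

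\bibitem[Se2]{Se2} J.-P.~Serre, \emph{Lectures on the Mordell-Weil theorem},
third edition, Vieweg, 1997.

\bibitem[Te]{Te} T.~Terasoma, \emph{Complete intersections with middle Picard
number $1$ defined over $\bbQ$}, Math. Z. \textbf{189} (1985), 289--296.

\bibitem[VdB1]{VdB1} M.~Van den Bergh, \emph{Cohen-Macaulayness of modules of
covariants}, Invent. Math. \textbf{106} (1991), 389--409.

\bibitem[VdB2]{VdB2} M.~Van den Bergh, \emph{A converse to Stanley's conjecture
for $\mathrm{Sl}_2$}, Proc. Amer. Math. Soc. \textbf{121} (1994), 47--51.

\bibitem[Vo]{Vo} C.~Voisin, \emph{Hodge theory and complex algebraic
geometry~II}, Cambridge Univ. Press, 2003.

\end{thebibliography}

\end{document}
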